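\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\K}{\mathbf{K}}
\newcommand{\tp}{\operatorname{tp}}

\title{Stacking Up Boxes:\\ The FMP for $\K\oplus\Box^m p\to\Box^{m+k}p$, and a Dichotomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An old problem, attributed to Segerberg, asks whether the modal logics $\K\oplus\Box^np\to\Box^mp$ have the finite model property (FMP). Knudstorp recently settled the case $n>m$. We prove that the answer is yes for all $n$ and $m$, and that the logics of $n$-transitive frames have the FMP as well. With two axioms the answer changes: $\K\oplus\{\Box^3p\to\Box^2p,\ \Box^4p\to\Box^5p\}$ is undecidable and lacks the FMP. We determine exactly which sets of formulas $\Box^np\to\Box^mp$ axiomatize a logic with the FMP, and show that all other such sets axiomatize undecidable logics.
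\end{abstract}

\section{Introduction}

A textbook filtration shows that $\mathbf{K4}=\K\oplus\Box p\to\Box\Box p$ has the finite model property (FMP). Adding one box on each side gives
\[
  \K\oplus\Box\Box p\to\Box\Box\Box p,
\]
and the argument breaks down: a path of length three must now be shortened through an intermediate point, and every new point creates new paths. This logic is the best-known open case of the following problem.
\begin{equation}
  \text{Does $\K\oplus\Box^np\to\Box^mp$ have the FMP for all $n$ and $m$?}\tag{P}\label{P}
\end{equation}
Chagrov and Zakharyaschev \cite[Problem 11.2]{CZ} trace it to Segerberg and also ask about the logics of $n$-transitive frames; see also \cite[Problem 6]{WZ}. Behind \eqref{P} lies a wider question on \emph{modal reduction principles}, the implications between two strings of modalities applied to $p$. Zakharyaschev \cite{Z} showed that adding any set of these to $\mathbf{K4}$ yields a logic with the FMP, and raised the corresponding question over $\K$.

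Gabbay \cite{Gabbay} dealt with \eqref{P} when one exponent is $1$. For $n>m$, Lyon and Ostropolski-Nalewaja \cite{LO} addressed decidability, and Knudstorp \cite{Kn} proved the FMP, for any set of axioms of this direction. For $1<n<m$, Kudinov and Shapirovsky \cite{KS17} obtained the FMP after adding an axiom of bounded height. The FMP is also known for various pretransitive subframe logics \cite{KS24,Dv}. The case $1<n<m$ of \eqref{P} itself has remained open.\footnote{The preprint \cite{LM} announces the case $n=2$, $m=3$. However, the complement operation of the finite algebra constructed there is not well defined: in the notation of that paper, for $T=\{\top,\bot,p\}$ one has $[\![\neg p]\!]=[\![\bot]\!]$ but $[\![\neg\neg p]\!]\neq[\![\neg\bot]\!]$. The later papers \cite{Dv,Kn} list this case as open.}

We answer \eqref{P} affirmatively in all cases, and do the same for $n$-transitivity. It is then natural to expect that \emph{every} set of formulas $\Box^np\to\Box^mp$ axiomatizes a logic with the FMP. This is false: the logic
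\[
  \K\oplus\{\Box^3p\to\Box^2p,\ \Box^4p\to\Box^5p\}
\]
is undecidable and lacks the FMP. Zakharyaschev's question over $\K$ therefore has a negative answer. Our main result, Theorem~\ref{thm:main}, gives an arithmetical condition on the set of axioms that is equivalent both to the FMP and to decidability. It also classifies the global consequence relations.

The positive results rest on Kruskal's tree theorem. That theorem has been used in modal logic before, for expanding products \cite{GKWZ} and recently for transitive intuitionistic modal logics \cite{Pi,GKMS,FD}. Here it provides finitely many successors of a point that can stand in for all the others as intermediate points of paths. For the negative results, the closest precedent is the undecidability of multimodal grammar logics \cite{FP}. Our encoding has only one modality available, and uses a stretched grid of the kind familiar from tiling problems on the hyperbolic plane and on Baumslag--Solitar groups \cite{Rob,AK}.

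Section~\ref{sec:setup} fixes notation, states a selection lemma and an encoding lemma, and derives the results from them. The two lemmas are proved in Section~\ref{sec:proofs}.

\section{Setup and Results}\label{sec:setup}

We work in the basic modal language and follow \cite{BRV} for standard notions. Relations are composed from left to right, $R^k$ is the $k$-fold composition of $R$, with $R^0$ the identity, and $R[x]$ is the set of successors of $x$. Paths may repeat points, and the length of a path is its number of edges.

Over $\K$, the axiom $\Box^bp\to\Box^ap$ is interchangeable with $\Diamond^ap\to\Diamond^bp$, which we identify with the pair $(a,b)\in\omega^2$. We call it an \emph{expansion} if $a<b$ and a \emph{contraction} if $a>b$. Throughout, $\Phi$ is an arbitrary set of such pairs. A \emph{$\Phi$-frame} is a frame $(W,R)$ with
\[
  R^a\subseteq R^b\qquad\text{for all }(a,b)\in\Phi,
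\]
and Sahlqvist's theorem says that $\K\oplus\Phi$ is the logic of these frames. Note that $R^a\subseteq R^b$ implies $R^{a+k}\subseteq R^{b+k}$ for every $k$.

A formula $\varphi$ is a \emph{global consequence} of $\theta$ in $\K\oplus\Phi$ if, in every model on a $\Phi$-frame in which $\theta$ is true everywhere, so is $\varphi$. The logic has the \emph{global FMP} if restricting to finite $\Phi$-frames does not change this relation. The case $\theta=\top$ is the FMP.

\begin{definition}\label{def:tame}
Let $m_\Phi$ be the least $b$ such that $\Phi$ contains a contraction $(a,b)$, with $m_\Phi=\infty$ if there is none. Let $M_\Phi$ be the submonoid of $(\omega,+,0)$ generated by the differences $b-a$ of the expansions $(a,b)\in\Phi$ with $a\le 1$. We call $\Phi$ \emph{tame} if
\[
  b-a\in M_\Phi\qquad\text{whenever $(a,b)\in\Phi$ and $a<b<m_\Phi$.}
\]
\end{definition}

For example, every set of contractions is tame, while $\{(2,3),(5,4)\}$ is not. We first record two elementary facts.

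\begin{fact}\label{fact:finite}
Every $\Phi$ has a finite subset with the same frames.
\end{fact}

\begin{proof}
Otherwise there is an infinite sequence $(a_i,b_i)$ in $\Phi$ in which no frame condition follows from the earlier ones. Put $\mu_i=\min(a_i,b_i)$ and $e_i=|a_i-b_i|>0$. Passing to a subsequence, we may assume that the pairs are all expansions or all contractions, and that $\mu_i$ and $e_i$ are non-decreasing. There are $0<i<j$ and $k\ge0$ with $e_j=e_i+ke_0$. For expansions, the conditions numbered $i$ and $0$ give
\[
  R^{\mu_j}\subseteq R^{\mu_j+e_i}\subseteq R^{\mu_j+e_i+e_0}\subseteq\dots\subseteq R^{\mu_j+e_j},
\]
and for contractions they give the reverse inclusions. So they imply condition $j$, a contradiction.
\end{proof}

Given a model and a finite subformula-closed set $\Sigma$, the \emph{type} $\tp(w)$ of a point $w$ is the set of members of $\Sigma$ true at $w$.

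\begin{fact}\label{fact:truth}
Let $(W,R,V)$ be a model, $(X,S)$ a frame, and $t\colon X\to\mathcal P(\Sigma)$. Suppose that
\begin{enumerate}
\item[\textup{(i)}] if $xSz$, then $t(x)=\tp(v)$ and $t(z)=\tp(w)$ for some $v,w$ with $vRw$;
\item[\textup{(ii)}] for every $x\in X$ there is $w\in W$ with $\tp(w)=t(x)$ and $\tp[R[w]]\subseteq t[S[x]]$.
\end{enumerate}
Then, under the valuation $p\mapsto\{x\mid p\in t(x)\}$, every $x\in X$ has type $t(x)$.
\end{fact}

\begin{proof}
Use induction on formulas. For $\Diamond\psi\in\Sigma$, if $xSz$ and $\psi\in t(z)$, then $\Diamond\psi\in t(x)$ by (i). If $\Diamond\psi\in t(x)$, then $\psi\in t(z)$ for some $z\in S[x]$ by (ii).
\end{proof}

\begin{definition}
A \emph{coloured frame} $(W,R,c)$ is a frame with a map $c$ from $W$ to a finite set of colours. For $v,w\in W$, let $P_N(v,w)$ be the set of colour sequences $c(y_0)\cdots c(y_\ell)$ of paths $v=y_0R\cdots Ry_\ell=w$ with $1\le\ell\le N$.
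\end{definition}

We can now state the two main lemmas. The first assumes no frame condition at all.

\begin{lemma}[Selection]\label{lem:selection}
Let $(W,R,c)$ be a coloured frame, $r\in W$, and $d,N\ge1$. There is a finite coloured frame $(X,S,c')$ with the following properties.
\begin{enumerate}
\item[\textup{(S1)}] Some point of $X$ has colour $c(r)$.
\item[\textup{(S2)}] For every $x\in X$ there is $w\in W$ with $c(w)=c'(x)$ and $c[R[w]]\subseteq c'[S[x]]$.
\item[\textup{(S3)}] If $a\ge0$ and $xS^az$, there are $v,w\in W$ and $k\ge0$, with $k=0$ in case $a\le1$, such that
\[
  vR^{a+kd}w,\qquad c(v)=c'(x),\qquad c(w)=c'(z),\qquad P_N(v,w)\subseteq P_N(x,z).
\]
\end{enumerate}
Here $P_N(v,w)$ is computed in $(W,R,c)$ and $P_N(x,z)$ in $(X,S,c')$.
\end{lemma}

\begin{lemma}[Encoding]\label{lem:encoding}
Suppose $\Phi$ is not tame. From a Turing machine one can compute a formula $\theta$ and a variable $q$ such that the machine never halts on the blank tape if and only if some model on a $\Phi$-frame makes $\theta$ true everywhere and $q$ true somewhere.
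\end{lemma}

The Selection Lemma takes care of all tame sets.

\begin{proposition}\label{prop:tame}
If $\Phi$ is tame, then $\K\oplus\Phi$ has the global FMP.
\end{proposition}

\begin{proof}
Let $(W,R,V)$ be a model on a $\Phi$-frame in which $\theta$ is true everywhere and $\varphi$ is false at $r$. We may assume that it is generated by $r$. Let $\Sigma$ consist of the subformulas of $\theta$ and $\varphi$, and put $m=m_\Phi$. If $m<\infty$, choose $d\ge1$ with $(m+d,m)\in\Phi$; otherwise put $d=1$.

\textbf{Case 1:} $m\ge1$, including $m=\infty$. Let $\Psi$ consist of the pairs $(a,b)\in\Phi$ with $b\ge m$, together with the expansions in $\Phi$ with $a\le1$. Every $\Psi$-frame satisfies $R\subseteq R^{1+e}$ for all $e\in M_\Phi$. A pair in $\Phi\setminus\Psi$ has $a=b$ or $2\le a<b<m$, so by tameness every $\Psi$-frame is a $\Phi$-frame. By Fact~\ref{fact:finite}, some finite $\Psi_0\subseteq\Psi$ has the same frames as $\Phi$. Let $N\ge1$ bound the numbers occurring in $\Psi_0$.

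Apply Lemma~\ref{lem:selection} to $(W,R,\tp)$, $r$, $d$ and $N$. Let $(a,b)\in\Psi_0$ and $xS^az$, and take $v,w,k$ from (S3). If $a\le1$, then $vR^aw$ and hence $vR^bw$. Otherwise $b\ge m$, and $vR^bw$ follows from
\[
  R^{a+kd}\subseteq R^{b+kd}\subseteq R^b.
\]
As $1\le b\le N$, the inclusion $P_N(v,w)\subseteq P_N(x,z)$ gives $xS^bz$. So $(X,S)$ is a finite $\Phi$-frame. Fact~\ref{fact:truth} applies to $t=c'$, by (S2) and the case $a=1$ of (S3). In the resulting model $\theta$ is true everywhere by (S2), and $\varphi$ is false somewhere by (S1).

\textbf{Case 2:} $m=0$, so that $R^d\subseteq R^0$. If a path of length $d$ starts at $r$, it is closed, and we extend it to a $d$-periodic path $(x_i)_{i\in\mathbb Z}$. Then $x_iRy$ implies $x_{i+1-d}R^dy$, whence $y=x_{i+1}$. Thus $W$ is already finite. If no path of length $d$ starts at $r$, then all paths in $W$ are shorter than $d$. By induction on the length of a longest path from a point, there are finitely many bisimilarity classes with respect to the variables in $\Sigma$. The quotient is a finite p-morphic image, and is the required model.
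\end{proof}

The next proposition is Knudstorp's theorem \cite{Kn}. We need it for all exponents, including $0$ and $1$, and include a short proof. It uses his filtration relation, applied to one copy of the model at each level.

\begin{proposition}[Knudstorp]\label{prop:exp}
If $\Phi$ contains no contraction, then $\K\oplus\Phi$ has the FMP.
\end{proposition}

\begin{proof}
Let $\varphi$, of modal depth $k$, be satisfied in a model $(W,R,V)$ on a $\Phi$-frame. Write $\sim_i$ for $i$-bisimilarity with respect to the variables of $\varphi$. There are finitely many pairs $[x]_i:=(i,x/{\sim_i})$ with $x\in W$ and $0\le i\le k$. Give $[x]_i$ the valuation of $x$ on these variables, and put
\[
  [x]_i\,S\,[y]_j\quad\text{iff}\quad i=0,\ \text{ or }\ i\ge1,\ j\ge i-1\text{ and }xRy'\sim_{i-1}y\text{ for some }y'.
\]
This does not depend on representatives. For $i\geq 1$, $xRy$ implies $[x]_iS[y]_{i-1}$. By induction on formulas in the variables of $\varphi$, the points $[x]_i$ and $x$ agree on those of depth at most $i$, so $\varphi$ is satisfied. By induction on $\ell\le i$,
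\begin{equation}\label{eq:lift}
  [x]_i\,S^\ell\,[z]_j\quad\text{implies}\quad j\ge i-\ell\ \text{ and }\ xR^\ell z'\sim_{i-\ell}z\text{ for some }z'.
\end{equation}

Now let $(a,b)\in\Phi$, $a<b$, and $[x]_iS^a[z]_j$. If $i\ge b$, then \eqref{eq:lift} and $R^a\subseteq R^b$ give a path $x=w_0R\cdots Rw_b\sim_{i-a}z$. Then $[w_0]_i,\dots,[w_{b-1}]_{i-b+1},[z]_j$ is an $S$-path of length $b$. If $i<b$, some $R$-path of length $i$ starts at $x$: use \eqref{eq:lift} with $\ell=\min(i,a)$, followed by $R^a\subseteq R^b$ if $a<i$. This yields an $S$-path of length $i$ from $[x]_i$ to a point $[y]_0$. That point sees itself and $[z]_j$, so again $[x]_iS^b[z]_j$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $\Phi$ be any set of formulas $\Diamond^ap\to\Diamond^bp$ with $a,b\ge0$, and let $L=\K\oplus\Phi$.
\begin{enumerate}
\item[\textup{(a)}] $L$ has the FMP iff $L$ is decidable iff $\Phi$ is tame or contains no contraction.
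\item[\textup{(b)}] $L$ has the global FMP iff global consequence in $L$ is decidable iff $\Phi$ is tame.
\end{enumerate}
\end{theorem}

\begin{proof}
By Fact~\ref{fact:finite}, the $\Phi$-frames are defined by one first-order sentence. Hence $L$ and its global consequence relation are recursively enumerable, and being a finite $\Phi$-frame is decidable. So in both (a) and (b), the first condition implies the second. The third implies the first by Propositions~\ref{prop:tame} and~\ref{prop:exp}.

Suppose $\Phi$ is not tame. By Lemma~\ref{lem:encoding}, a given machine halts iff $\neg q$ is a global consequence of $\theta$, which completes (b). Suppose that $\Phi$ also contains a contraction $(n,m)$. In a $\Phi$-frame, whatever is reachable from a point is then reachable in fewer than $n$ steps. Passing to generated submodels, we see that the machine halts iff
\[
  \Big(\bigwedge_{i<n}\Box^i\theta\Big)\to\neg q
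\]
belongs to $L$. This completes (a).
\end{proof}

\begin{corollary}
For all $n,m\ge0$, the logic $\K\oplus\Box^np\to\Box^mp$ has the FMP and is decidable. The same holds for every logic axiomatized by a set of formulas $\Box^np\to\Box^mp$ with $n<m$.
\end{corollary}

\begin{corollary}
The logic $\K\oplus\{\Box^3p\to\Box^2p,\ \Box^4p\to\Box^5p\}$ is undecidable and lacks the FMP. Moreover, global consequence in $\K\oplus\Box^np\to\Box^mp$ is undecidable exactly when $n>m>1$.
\end{corollary}

The exponent $5$ cannot be lowered. If all exponents in $\Phi$ are at most $4$, then either $\Phi$ contains no contraction, or $m_\Phi\le3$ and $\Phi$ is tame.

The question about $n$-transitivity is settled by a second application of the Selection Lemma, this time to clusters.

\begin{theorem}\label{thm:ntrans}
For every $n\ge0$, the logic $\K\oplus\Diamond^{n+1}p\to\bigvee_{i\le n}\Diamond^ip$ has the FMP, and hence is decidable.
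\end{theorem}

\begin{proof}
By Sahlqvist's theorem, this is the logic of the \emph{$n$-transitive} frames, in which whatever is reachable from a point is reachable in at most $n$ steps. Let $\varphi$ hold at $r$ in a model $(W,R,V)$ on such a frame, and let $\Sigma$ be its set of subformulas. A \emph{cluster} is a class of points mutually reachable in zero or more steps. For distinct clusters, write $K<K'$ if $K'$ is reachable from $K$; this relation is transitive. Colour $K$ by $c(K)=\tp[K]$. Apply Lemma~\ref{lem:selection} to the clusters ordered by $<$, with the cluster of $r$, $d=1$ and $N=n+1$, to obtain $(X,S,c')$.

Let $Y=\{(x,s)\mid x\in X,\ s\in c'(x)\}$. Put $(x,s)\,S'\,(z,t)$ iff
\[
  (x=z\text{ or }xSz)\quad\text{and}\quad s=\tp(v),\ t=\tp(w)\text{ for some $v,w$ with }vRw.
\]
The map $(x,s)\mapsto s$ satisfies (i) of Fact~\ref{fact:truth} by definition. For (ii), take the cluster $K$ that (S2) provides for $x$, and $w\in K$ of type $s$. Let $wRw'$. If $w'\in K$, then $(x,s)S'(x,\tp(w'))$. Otherwise $w'$ lies in a cluster $K'>K$. Then $c(K')=c'(z)$ for some $z\in S[x]$, and $(x,s)S'(z,\tp(w'))$. So (ii) holds, and by (S1) the formula $\varphi$ is satisfiable in the finite frame $(Y,S')$.

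To check $n$-transitivity, let $(z,t)$ be reachable from $(x,s)$. Then $xS^az$ for some $a\ge0$. Take clusters $K,K'$ from (S3), so that $K=K'$ if $a=0$ and $K<K'$ otherwise. Choose $v\in K$ of type $s$, $w\in K'$ of type $t$, and an $R$-path from $v$ to $w$ of length at most $n$. It visits clusters $K=K_0<\dots<K_j=K'$ with $j\le n$. There is a path $x=x_0S\cdots Sx_j=z$ with $c'(x_i)=c(K_i)$. Indeed, if $a=0$ then $j=0$ and $x=z$, and if $a\ge1$ then $j\ge1$ and (S3) applies. Replacing each point $y\in K_i$ on the $R$-path by $(x_i,\tp(y))$ gives an $S'$-path of length at most $n$ from $(x,s)$ to $(z,t)$.
\end{proof}

\section{Proof of the Selection and Encoding Lemmas}\label{sec:proofs}

\subsection{Round One: The Selection Lemma}

We compare points by the finite coloured trees that can be found above them, where an edge of a tree may be stretched to a path of any length $1+kd$. Kruskal's theorem has two consequences for this comparison. Finitely many successors of a point dominate all its other successors, and every infinite path contains two equivalent points. Selecting only dominating successors therefore produces a finite frame.

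We use the following weak form of the tree theorem.

\begin{fact}[Kruskal \cite{Kr}]\label{fact:kruskal}
Let $\tau_0,\tau_1,\dots$ be finite rooted trees with nodes labelled from one finite set. There are $i<j$ and an injection from the nodes of $\tau_i$ to those of $\tau_j$ that preserves labels and the ancestor relation.
\end{fact}

A preorder is a \emph{well-quasi-order} if every infinite sequence has terms $\tau_i\le\tau_j$ with $i<j$. A set is \emph{directed} if it is nonempty and contains an upper bound for any two of its members. The next fact is standard.

\begin{fact}\label{fact:wqo}
In a well-quasi-order, \textup{(a)} there is no infinite strictly decreasing sequence of downsets; \textup{(b)} every downset is a finite union of directed downsets; and \textup{(c)} a directed set contained in a finite union of downsets is contained in one of them.
\end{fact}

\begin{proof}
(a) If $D_0\supsetneq D_1\supsetneq\cdots$, choose $\tau_i\in D_i\setminus D_{i+1}$. Then $\tau_i\not\le\tau_j$ for all $i<j$. (b) By (a), a counterexample $D$ could be taken minimal. It is nonempty and not directed, so some $\sigma,\tau\in D$ have no upper bound in $D$. Then $D$ is the union of the smaller downsets $\{\rho\in D\mid\sigma\not\le\rho\}$ and $\{\rho\in D\mid\tau\not\le\rho\}$, a contradiction. (c) Otherwise, pick for each downset a member of the directed set outside it. An upper bound of these members lies in none of the downsets.
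\end{proof}

\begin{proof}[Proof of the Selection Lemma~\ref{lem:selection}]
Put $T=\bigcup_{k\ge0}R^{1+kd}$. Regard $(W,R,T,c)$ as a first-order structure, with a relation symbol for $T$ and a unary predicate for each colour. It has an $\omega$-saturated elementary extension \cite[Section 5.1]{CK}. In such an extension, every finitely satisfiable set of formulas in finitely many free variables and parameters is realized. Call its domain $W^*$, and keep the names $R,T,c$. By elementarity, $W^*$ satisfies
\begin{equation}\label{eq:T}
  R\subseteq T\qquad\text{and}\qquad T^{1+kd}\subseteq T\quad\text{for all }k\ge0.
\end{equation}
We work in $W^*$ until the last paragraph of the proof.

\medskip\noindent\textbf{Step 1: Trees.}
By a \emph{tree} we mean a finite rooted tree with coloured nodes, up to isomorphism. A point $x$ \emph{realizes} a tree $\tau$ if there is a colour-preserving map $g$ from its nodes to $W^*$ that sends the root to $x$ and has $g(u)Tg(u')$ whenever $u'$ is a child of $u$. This is expressed by a first-order formula $\tau(x)$. Write $\sigma\le\tau$ if every point realizing $\tau$ realizes $\sigma$.

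This preorder is a well-quasi-order. Given trees $\tau_0,\tau_1,\dots$, label each node by its colour, its depth modulo $d$, and whether it is the root. Fact~\ref{fact:kruskal} gives $i<j$ and an injection $e\colon\tau_i\to\tau_j$, which preserves the root and the colours. If $u'$ is a child of $u$, then $e(u')$ is a descendant of $e(u)$ at distance $1+kd$ for some $k\ge0$. By \eqref{eq:T}, composing $e$ with a realization of $\tau_j$ gives a realization of $\tau_i$ at the same point. Hence $\tau_i\le\tau_j$.

Let $I(x)$ be the set of trees realized by $x$. It is a downset. It is also directed, because two of its members can be glued at their roots. Write
\[
  x\sqsupseteq y\quad\text{iff}\quad I(x)\supseteq I(y),
\]
and call $x,y$ \emph{equivalent} if $I(x)=I(y)$. One-node trees show that $x\sqsupseteq y$ implies $c(x)=c(y)$. We also have
\begin{equation}\label{eq:sim}
  {\sqsupseteq}\circ T\ \subseteq\ T\circ{\sqsupseteq}.
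\end{equation}
To see this, let $x'\sqsupseteq x$ and $xTy$. For $\tau\in I(y)$, the tree with a root of colour $c(x)$ and the single immediate subtree $\tau$ is realized by $x$, hence by $x'$. So some $T$-successor of $x'$ realizes $\tau$. As $I(y)$ is directed, the set $\{x'Tv\}\cup\{\tau(v)\mid\tau\in I(y)\}$ is finitely satisfiable. Saturation gives $y'$ with $x'Ty'\sqsupseteq y$.

Now define
\[
  Q:={\sqsupseteq}\circ R\circ{\sqsupseteq}.
\]
Then $R\subseteq Q$, and \eqref{eq:T} and \eqref{eq:sim} give
\begin{equation}\label{eq:Q}
  Q^a\subseteq T^a\circ{\sqsupseteq}\qquad\text{for all }a\ge1.
\end{equation}
Fix a set $U\subseteq W^*$ that contains $r$ and meets every equivalence class exactly once.

\medskip\noindent\textbf{Step 2: Dominating successors.}
We claim that for every $x\in U$ there is a finite set $F(x)\subseteq Q[x]\cap U$ such that
\begin{equation}\label{eq:dom}
  \text{for every $y\in Q[x]$ there is $y'\in F(x)$ with $y'\sqsupseteq y$.}
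\end{equation}
By Fact~\ref{fact:wqo}(b), the downset $\bigcup_{y\in Q[x]}I(y)$ is a union of finitely many directed downsets $J_1,\dots,J_n$. For each $i$, consider the following set of formulas in the variables $v,w$:
\[
  \{\neg\sigma(v)\mid\sigma\notin I(x)\}\ \cup\ \{vRw\}\ \cup\ \{\tau(w)\mid\tau\in J_i\}.
\]
Finitely many trees from $J_i$ have an upper bound in $J_i$, so they all belong to $I(y)$ for one $y\in Q[x]$. The points witnessing $x\sqsupseteq vRw\sqsupseteq y$ then satisfy the corresponding formulas. By saturation, some pair $v_i,w_i$ satisfies the whole set. Thus $x\sqsupseteq v_iRw_i$ and $J_i\subseteq I(w_i)$. Let $F(x)$ consist of the representatives in $U$ of $w_1,\dots,w_n$; these lie in $Q[x]$. For $y\in Q[x]$, Fact~\ref{fact:wqo}(c) gives $I(y)\subseteq J_i$ for some $i$, which proves \eqref{eq:dom}.

\medskip\noindent\textbf{Step 3: Finiteness.}
Let $X$ be the least set that contains $r$ and includes $F(x)$ whenever it contains $x$. The repetition-free finite sequences $r=x_0,x_1,\dots,x_n$ with $x_{i+1}\in F(x_i)$ form a finitely branching tree, and every point of $X$ ends one of them. If $X$ were infinite, K\H{o}nig's lemma would give an infinite $Q$-path $x_0,x_1,\dots$ of distinct, and hence inequivalent, points of $U$.

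Choose an infinite set of indices, all congruent modulo $d$, at which the colour is the same. For $i<j$ in this set, \eqref{eq:Q} gives $y$ with $x_iT^{j-i}y\sqsupseteq x_j$. Then $c(y)=c(x_i)$, and by \eqref{eq:T},
\[
  T[y]\subseteq T^{j-i+1}[x_i]\subseteq T[x_i].
\]
So a realization of a tree at $y$ remains a realization when the root is sent to $x_i$ instead. It follows that $I(x_i)\supseteq I(y)\supseteq I(x_j)$. We obtain an infinite strictly decreasing sequence of downsets, contrary to Fact~\ref{fact:wqo}(a). Hence $X$ is finite. Let $S$ and $c'$ be the restrictions of $Q$ and $c$ to $X$. Condition (S1) is immediate.

\medskip\noindent\textbf{Step 4: Moving paths into $X$.}
We claim that for $x,z\in X$ and $v,w\in W^*$,
\begin{equation}\label{eq:paths}
  x\sqsupseteq v\ \text{ and }\ w\sqsupseteq z\qquad\text{imply}\qquad P_N(v,w)\subseteq P_N(x,z),
\end{equation}
where the left set refers to $R$-paths in $W^*$ and the right one to $S$-paths in $X$. Let $v=y_0R\cdots Ry_\ell=w$ with $\ell\ge1$, and put $x_0=x$. Suppose that $x_i\in X$ with $x_i\sqsupseteq y_i$ has been chosen and $i+1<\ell$. Then $x_iQy_{i+1}$, so \eqref{eq:dom} gives $x_{i+1}\in F(x_i)$ with $x_{i+1}\sqsupseteq y_{i+1}$. At the last step we have
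\[
  x_{\ell-1}\sqsupseteq y_{\ell-1}\,R\,w\sqsupseteq z,
\]
so $x_{\ell-1}Sz$. The $S$-path $x_0,\dots,x_{\ell-1},z$ has the same colours as $y_0,\dots,y_\ell$, which proves \eqref{eq:paths}.

\medskip\noindent\textbf{Step 5: Returning to $W$.}
Let $xS^az$. There are $v,w\in W^*$ with $x\sqsupseteq v$ and $w\sqsupseteq z$ such that $vR^aw$ if $a\le1$ and $vT^aw$ if $a\ge2$. For $a=0$ take $v=w=x$, for $a=1$ use the definition of $Q$, and for $a\ge2$ use \eqref{eq:Q}. These points have colours $c'(x)$ and $c'(z)$, and they satisfy the inclusion in \eqref{eq:paths}.

That inclusion only forbids finitely many colour sequences on paths from $v$ to $w$. So the existence of a pair with this relation, these colours and this inclusion is a first-order sentence without parameters, and it holds in $W$ too. In $W$ we have $T^a=\bigcup_{k\geq 0}R^{a+kd}$ for $a\ge1$, which yields (S3). Similarly, for $x\in X$, \eqref{eq:dom} and $R\subseteq Q$ show that all $R$-successors of $x$ in $W^*$ have colours in $c'[S[x]]$. The existence of a point of colour $c'(x)$ with this property is again a first-order sentence, which yields (S2).
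\end{proof}

\begin{remark}
The proof gives no explicit bound on the size of $X$, and we do not determine the complexity of the logics shown to be decidable.
\end{remark}

\subsection{Round Two: The Encoding Lemma}

Suppose that $\Phi$ is not tame, and write $M=M_\Phi$. For the rest of the paper, fix an expansion $(a,b)\in\Phi$ with
\[
  b<m_\Phi\qquad\text{and}\qquad b-a\notin M,
\]
choosing $b$ as small as possible. Then $2\le a<b$.

We use the condition $R^a\subseteq R^b$ to build each row of a computation from the preceding row. The first sublemma lets us impose this condition on selected pairs of points only, and disregard the rest of $\Phi$.

\begin{lemma}[Extension]\label{lem:extension}
Let $(G,\to)$ be a frame and $E\subseteq G\times G$. Suppose that for each $(x,z)\in E$, every path from $x$ to $z$ of length less than $b$ has length $a$, and that if there is such a path, there is also one of length $b$. Then there is a $\Phi$-frame $(W,R)$ with $G\subseteq W$ and ${\to}\subseteq R$ such that, for $(x,z)\in E$, every $R$-path of length $b$ from $x$ to $z$ is a path of $(G,\to)$.
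\end{lemma}

\begin{proof}
We extend $G$ in three stages.

First, let $G_1=G\times\omega$, identifying $x$ with $(x,0)$. Keep the edges of $G$, and add a \emph{vertical} edge from $(x,j)$ to $(x,j')$ whenever $j'-j+1\in M$. For positive $e\in M$, every point lies on a closed path of length $e$: go from $j$ to $j+e-1$ and descend one step at a time. Conversely, the length of a closed vertical path is the sum of the numbers $j'-j+1$ along it, and so lies in $M$. Hence a path in $G_1$ between points of $G$ consists of a path in $G$, with the same endpoints, and inserted closed vertical paths whose total length is in $M$.

Second, for each $(v,w)\in(G_1\times G_1)\setminus E$, add a \emph{bridge}: a path of length $b$ from $v$ to $w$ whose $b-1$ interior points are new and reflexive.

Third, add a path of $b$ new reflexive points $u_1,\dots,u_b$. Let every point, old or new, see $u_1$, and let $u_b$ see every point. Call the result $(W,R)$. The last two stages add no edges between points of $G_1$.

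Let $(a',b')\in\Phi$. If $b'>b$, paths through the $u_i$ show that $R^{b'}=W\times W$. If $b'\le b$, then $b'<m_\Phi$, so $a'\le b'$. When $b'<b$, the minimality of $b$ gives $b'-a'\in M$. Every point lies on a closed path of that length, so $R^{a'}\subseteq R^{b'}$. There remains the case $a'<b'=b$. Consider a path of length $a'$ from $v$ to $w$. If it visits a point outside $G_1$, that point is reflexive, and we can lengthen the path there. If it lies in $G_1$ and $(v,w)\notin E$, use the bridge. If it lies in $G_1$ and $(v,w)\in E$, deleting the vertical edges leaves a path in $G$ of length less than $b$, and the hypothesis supplies one of length $b$. Thus $(W,R)$ is a $\Phi$-frame.

Finally, take a path of length $b$ from $x$ to $z$ with $(x,z)\in E$. If it visited one $u_i$, it would visit all of them and be longer than $b$. If it entered a bridge, it would have to cross it completely, and so would coincide with it. This is impossible, because $(x,z)$ has no bridge. So the path lies in $G_1$, and $b=\ell+e$, where $e\in M$ counts its vertical edges and $\ell$ is the length of a path in $G$ from $x$ to $z$. By hypothesis $\ell\in\{a,b\}$. Since $b-a\notin M$, we get $e=0$.
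\end{proof}

We now define the frame to which this lemma will be applied. Put $\alpha=a-1$ and $\beta=b-1$, so that $1\le\alpha<\beta$.

\paragraph{The grid.}
Let $G$ have points $v_{i,j}$ for $i,j\ge0$, where all the $v_{i,0}$ are identified with a single origin $o$. Its edges are
\[
  \text{\emph{row edges} }\ v_{i,j}\to v_{i,j+1}\quad(i,j\ge0),\qquad
  \text{\emph{cross edges} }\ v_{i+1,\beta k}\to v_{i,\alpha k+1}\quad(i\ge0,\ k\ge1).
\]
The edge $v_{i+1,\beta k}\to v_{i,\alpha k+1}$ is present for $k=0$ too, as a row edge. For $i,k\ge0$, the \emph{cell} $(i,k)$ consists of two paths with the same endpoints, its \emph{short side} and its \emph{long side}:
\begin{align*}
  &v_{i+1,\beta k}\to v_{i,\alpha k+1}\to v_{i,\alpha k+2}\to\dots\to v_{i,\alpha k+a},\\
  &v_{i+1,\beta k}\to v_{i+1,\beta k+1}\to\dots\to v_{i+1,\beta k+\beta}\to v_{i,\alpha k+a}.
\end{align*}
Their lengths are $a$ and $b$. As $\alpha k+a=\alpha(k+1)+1$, the last edge of the long side of cell $(i,k)$ is the first edge of the short side of cell $(i,k+1)$.

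\paragraph{The computation.}
Fix a deterministic Turing machine, started at position $0$ of a two-way infinite blank tape. We let a halting configuration repeat forever. Write configurations over the usual finite alphabet $A$ of tape symbols and state--symbol pairs, with blank $\sqcup$. A function $f\colon A^3\to A$ gives the next content of a position from the current contents of its left neighbour, itself, and its right neighbour. Let $\gamma_i(n)$ be the content of position $n-i-1$ at time $i$. Then $\gamma_i(n)=\sqcup$ for $n\le0$, $\gamma_0(n)=\sqcup$ for $n\ge2$, and
\[
  \gamma_{i+1}(n)=f\big(\gamma_i(n-2),\gamma_i(n-1),\gamma_i(n)\big).
\]

Let $\#$ be a new padding symbol. Consider the transducer with state set $A^2$ and initial state $(\sqcup,\sqcup)$ that acts as follows in state $(e,e')$. On reading $e''\in A$, it writes $f(e,e',e'')$ and enters state $(e',e'')$. On reading $\#$, it writes $\#$ and keeps its state. Let $\pi_0$ be the infinite word $\gamma_0(1)\gamma_0(2)\cdots$. To obtain $\pi_{i+1}$, cut $\pi_i$ into blocks of length $\alpha$, append $\beta-\alpha$ copies of $\#$ to each block, and run the transducer on the resulting word. By induction, deleting all $\#$ from $\pi_i$ leaves $\gamma_i(1)\gamma_i(2)\cdots$.

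We record these runs by letters $\lambda_{i,j}$, for $i\geq 0$ and $j\in\mathbb Z$, from the disjoint union
\[
  B=\{\triangleright\}\ \uplus\ A\ \uplus\ \big((A\cup\{\#\})\times A^2\big).
\]
For $j\le0$, let $\lambda_{i,j}={\triangleright}$. For $j\ge1$, let $\lambda_{0,j}$ be the $j$th symbol of $\pi_0$, and let $\lambda_{i+1,j}$ be the $j$th symbol of $\pi_{i+1}$ paired with the state of the transducer just after writing it. Reading $\triangleright$ as the initial state, we can compute from the machine a map $\delta\colon B^{1+\alpha}\to B^\beta$ such that for all $i,k\ge0$,
\begin{equation}\label{eq:delta}
  \lambda_{i+1,\beta k+1}\cdots\lambda_{i+1,\beta k+\beta}
  =\delta(\lambda_{i+1,\beta k},\ \lambda_{i,\alpha k+1},\dots,\lambda_{i,\alpha k+\alpha}).
\end{equation}
Call a letter of $B$ \emph{halting} if it, or its first component, is a state--symbol pair with a halting state. The machine halts iff some $\lambda_{i,j}$ is halting.

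\paragraph{The colours.}
Let $C=\{\mathsf o\}\cup(\mathbb Z_b\times\mathbb Z_{b\beta}\times B^{a+1})$. Colour $G$ by $c(o)=\mathsf o$ and
\[
  c(v_{i,j})=(i\bmod b,\ j\bmod b\beta,\ \lambda_{i,j-a}\cdots\lambda_{i,j})\qquad(j\ge1).
\]
A pair $(s,t)\in C^2$ is \emph{active} if $t=(i,j,t_0\cdots t_a)$ and one of the following holds:
\begin{enumerate}
\item[(A1)] $s=\mathsf o$, $t_0={\triangleright}$ and $t_1\ne{\triangleright}$;
\item[(A2)] $s=(i+1,\beta k,s_0\cdots s_a)$, where $0\le k<b$ and $j\equiv\alpha k+a\pmod b$.
\end{enumerate}
In case (A1), put $k=0$ and $s_0=\dots=s_a={\triangleright}$. In both cases, define
\[
  s_{a+1}\cdots s_{a+\beta}:=\delta(s_a,t_1,\dots,t_\alpha),\qquad
  g_\ell(s,t):=(i+1,\ \beta k+\ell,\ s_\ell\cdots s_{\ell+a})\in C
\]
for $1\le\ell\le\beta$.

\begin{lemma}[Cells]\label{lem:cells}
\textup{(a)} If a cell runs from $x$ to $z$, then $(c(x),c(z))$ is active, and the $\ell$th interior point of its long side has colour $g_\ell(c(x),c(z))$.

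\textup{(b)} If $x,z\in G$ and $(c(x),c(z))$ is active, then every path in $G$ from $x$ to $z$ of length at most $b$ is a side of a cell.
\end{lemma}

\begin{proof}
(a) For the cell $(i,k)$, condition (A1) holds if $k=0$, and (A2) holds with $k\bmod b$ otherwise. In either case $s_n=\lambda_{i+1,\beta k-a+n}$ and $t_n=\lambda_{i,\alpha k+n}$ for $0\le n\le a$. The claim now follows from \eqref{eq:delta}.

(b) No edge enters $o$, and cross edges leave only points whose second index is a positive multiple of $\beta$. Recall that $b=\beta+1$.

In case (A1), we have $x=o$ and $z=v_{i,a}$ for some $i$. A path without cross edges is the short side of cell $(i,0)$. Any other path needs at least $\beta$ row edges before its first cross edge. It therefore consists of exactly $\beta$ row edges followed by a cross edge, and is a long side.

In case (A2), we have $x=v_{i',\beta k}$ and $z=v_{i,j}$ with $k,j\ge1$, where $i'\equiv i+1$ and $j\equiv\alpha k+a$ modulo $b$. The number of cross edges on the path is $i'-i$. It lies between $0$ and $b$, so it equals $1$. This cross edge is preceded by either $\beta$ or $0$ row edges. In the first event, the path is the long side of cell $(i,k)$. In the second, if the path has length $\ell$, then $j=\alpha k+\ell$. Hence $\ell\equiv a\pmod b$, and $1\le\ell\le b$ forces $\ell=a$. The path is then the short side of cell $(i,k)$.
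\end{proof}

\begin{proof}[Proof of the Encoding Lemma~\ref{lem:encoding}]
Take a variable $p_s$ for each $s\in C$, put $q=p_{\mathsf o}$, and let $\theta$ be the conjunction of the following formulas:
\begin{align}
  &p_{c(v_{0,j})}\to\Diamond p_{c(v_{0,j+1})} &&\text{for }j\ge0,\label{f:row}\\
  &p_s\to\Box^\ell\big(\Diamond^{b-\ell}p_t\to p_{g_\ell(s,t)}\big) &&\text{for $(s,t)$ active and }1\le\ell\le\beta,\label{f:cell}\\
  &\neg p_s &&\text{for $s\neq\mathsf o$ whose last letter is halting.}\label{f:halt}
\end{align}
For $j\ge a+2$, the sequence $c(v_{0,j})$ has period $b\beta$. So there are finitely many conjuncts, and $\theta$ is computable from the machine.

Suppose that the machine never halts. Let $E$ be the set of pairs in $G$ whose colours form an active pair. By Lemma~\ref{lem:cells}(b), the hypothesis of Lemma~\ref{lem:extension} holds. On the resulting $\Phi$-frame, make $p_s$ true exactly at the points of $G$ of colour $s$. Then $q$ holds at $o$, and \eqref{f:halt} holds everywhere. A colour that occurs in row $0$ occurs only there, and it determines the next colour in that row. This gives \eqref{f:row}. For \eqref{f:cell}, consider a path of length $b$ from a $p_s$-point to a $p_t$-point, with $(s,t)$ active. By Lemma~\ref{lem:extension}, it is a path of $G$. By Lemma~\ref{lem:cells}, it is the long side of a cell, and its $\ell$th interior point has colour $g_\ell(s,t)$. Hence $\theta$ is true everywhere.

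Conversely, let $(W,R,V)$ be a model on a $\Phi$-frame in which $\theta$ is true everywhere and $q$ is true at $r$. We construct a map $h\colon G\to W$ that preserves edges and makes $p_{c(v)}$ true at $h(v)$ for every $v$. Put $h(o)=r$, and define $h$ along row $0$ by \eqref{f:row}.

Suppose that $h$ has been defined on row $i$, and on row $i+1$ up to $v_{i+1,\beta k}$, with
\begin{equation}\label{eq:inv}
  h(v_{i+1,\beta k})\ R\ h(v_{i,\alpha k+1}).
\end{equation}
For $k=0$, this is just the first edge of row $i$. Let $x$ and $z$ be the endpoints of cell $(i,k)$. Its short side shows that $h(x)R^ah(z)$, and therefore $h(x)R^bh(z)$. Map the interior points of the long side, in order, to those of a path witnessing this. By \eqref{f:cell} and Lemma~\ref{lem:cells}(a), the new images satisfy the required variables. The last edge of the path gives \eqref{eq:inv} for $k+1$. Induction on $k$, and then on $i$, defines $h$ on all of $G$.

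Thus $p_{c(v)}$ is true somewhere for every $v\in G$. By \eqref{f:halt}, no $\lambda_{i,j}$ is halting, so the machine never halts.
\end{proof}

\end{document}
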